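\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\G}{\mathbb{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\wsat}{wsat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}

\title{\bf The exponent of the threshold for stability\\ of weak saturation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kor\'andi and Sudakov asked for which $p$ the random graph $\G(n,p)$ has the same weak $K_s$-saturation number as $K_n$. We prove that, for every fixed $s\ge3$, the threshold for this property is $n^{-1/s}$ up to a polylogarithmic factor. For $s=3$, the only case in which the exponent was known, we determine the threshold up to a constant factor.\\[2mm]
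{\bf AMS Mathematics Subject Classification (2020):} 05C80, 05C35, 52C25, 60K35.
\end{abstract}

\section{Introduction}

Let $F$ and $G$ be graphs. A spanning subgraph $H$ of $G$ is {\sl weakly $F$-saturated} in $G$ if the remaining edges of $G$ can be added to $H$ one at a time so that each of them completes a new copy of $F$. This notion goes back to Bollob\'as \cite{Bol}. The least number of edges of such an $H$ is denoted by $\wsat(G,F)$. One may also require $H$ to be $F$-free, which does not change the minimum. By a theorem of Lov\'asz \cite{Lov}, $\wsat(K_n,K_s)=(s-2)n-\binom{s-1}{2}$. Kalai \cite{Kal} gave a proof based on rigidity of frameworks.

We say that an $n$-vertex graph $G$ has the property $\cA_s$ if $\wsat(G,K_s)=\wsat(K_n,K_s)$. Kor\'andi and Sudakov \cite{KS} showed that, for constant $p$, the random graph $\G(n,p)$ has $\cA_s$ with high probability (whp), and they asked how small $p$ can be. Bidgoli, Mohammadian, Tayfeh-Rezaie and Zhukovskii \cite{BMTZ} proved that $\cA_s$ has a threshold and that, up to logarithmic factors, it lies between $n^{-2/(s+1)}$ and $n^{-1/(2s-3)}$. To our knowledge, these are still the best bounds for $s\ge4$. For $s=3$, Cohen Antonir, Peled, Shapira, Tyomkyn and Zhukovskii \cite{CPSTZ} proved that $\cA_3$ holds whp if $p\ge(1+\varepsilon)n^{-1/3}$ and fails whp if $p<n^{-1/3-\varepsilon}$. They obtained a lower bound of order $n^{-1/3}$ when the weakly saturated tree is required to have diameter at most $n^{1/18-\varepsilon}$.

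In this paper, we find the exponent of the threshold for every $s$. We show that $\G(n,p)$ has $\cA_s$ whp if $p\ge(1+\varepsilon)n^{-1/s}$, and that whp it does not have $\cA_s$ if
$$p\le\begin{cases}c\,n^{-1/3}&\text{for } s=3,\\ n^{-1/s}(\ln n)^{-C}&\text{for } s\ge4,\end{cases}$$
where $c,C>0$ are absolute constants. Thus both bounds of \cite{BMTZ} are improved by a power of $n$ for every $s\ge4$, and the threshold for $\cA_3$ is $\Theta(n^{-1/3})$ with no restriction on the diameter. We do not know whether the logarithmic factor can be removed for $s\ge4$.

Most of the work goes into the lower bound. It rests on a local-to-global argument in the spirit of Gromov \cite{Gro}. Such arguments were applied to random complexes by Babson, Hoffman and Kahle \cite{BHK} and to weak $K_3$-saturation in \cite{CPSTZ}. For larger cliques, we use stresses of frameworks in place of cycles.

Section \ref{prelim} collects notation and known results. In Section \ref{structure}, we describe the structure of rigid graphs having $\cA_s$, and in Section \ref{local} we show that they contain many small dense subgraphs. The lower bound is deduced in Section \ref{lower}, and the upper bound is proved in Section \ref{upper}.

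\section{Preliminaries}\label{prelim}

Throughout, $s\ge3$ is fixed,
$$d=s-2\qquad\text{and}\qquad\rho(m)=dm-\binom{d+1}{2},$$
so that $\wsat(K_n,K_s)=\rho(n)$. Implicit constants depend only on $s$, and in Section \ref{upper} also on $\varepsilon$. A graph $Z$ has $|Z|$ vertices and $e(Z)$ edges. Subgraphs need not be induced, and a {\sl $j$-clique} is a complete subgraph on $j$ vertices. For a family $\cF$ of sets or graphs, $V(\cF)$ is the set of all their vertices.

\begin{theorem}[Theorem 3.3 of \cite{BMTZ}]\label{exists}
There is a function $r_s(n)$ such that $\cA_s$ holds whp in $\G(n,p)$ if $p\gg r_s$ and fails whp if $p\ll r_s$.
\end{theorem}

\begin{theorem}[Theorem 1.1 of \cite{CPSTZ}]\label{triangle}
If $\varepsilon>0$ is fixed and $p\ge(1+\varepsilon)n^{-1/3}$, then $\G(n,p)$ has $\cA_3$ whp.
\end{theorem}

The next statement is a direct consequence of Janson's inequality \cite[Theorem 2.18]{JLR}.

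\begin{lemma}\label{janson}
Let $J,T$ be disjoint vertex sets with $|J|\le3$ and $|T|\ge d$, and suppose that $t=|T|p^{|J|+(d-1)/2}\ge1$. With probability $1-\exp(-\Omega(t))$, there is a $d$-clique of $\G(n,p)$ in $T$ which is completely joined to $J$.
\end{lemma}

We now recall some standard facts on rigidity. Let $x:V\to\R^d$ be a configuration with coordinate functions $x^1,\dots,x^d$. Unless stated otherwise, $x$ is generic, that is, its coordinates are algebraically independent. A function on a subset of $V$ is {\sl affine} if it is a linear combination of $1,x^1,\dots,x^d$ there. An {\sl affine dependency} is a vector of $\R^V$ orthogonal to all affine functions.

The {\sl rigidity map} of a graph $Z$ sends $f:V(Z)\to\R^d$ to the vector
$$\big(\langle f(y)-f(z),\,x(y)-x(z)\rangle\big)_{yz\in E(Z)}.$$
Its kernel consists of the {\sl motions} of $Z$. The graph is {\sl rigid} if each motion is {\sl trivial}, that is, of the form $y\mapsto Qx(y)+q$ with $Q$ skew-symmetric. A trivial motion is determined by its values at $d$ affinely independent points. Hence the union of two rigid graphs sharing $d$ such points is rigid. Cliques in general position are rigid.

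A {\sl stress} of $Z$ is a symmetric $V\times V$ matrix whose rows are affine dependencies and whose off-diagonal entries vanish outside $E(Z)$. Through these entries, the space $\mathsf S(Z)$ of stresses is the orthogonal complement of the image of the rigidity map. Therefore,
\begin{equation}\label{rank}
e(Z)=d|Z|-\dim\{\text{motions of }Z\}+\dim\mathsf S(Z).
\end{equation}
In particular, $e(Z)-\dim\mathsf S(Z)\le\rho(|Z|)$ when $|Z|>d$, with equality for rigid $Z$.

An $s$-set $K$ in general position supports a unique affine dependency $\lambda_K$ up to scaling. We take its entries on $K$ to be the usual signed minors, so they are nonzero and depend polynomially on $x$. A function $g$ is affine on $K$ if and only if $\langle\lambda_K,g\rangle=0$. The matrix $\omega_K=\lambda_K\lambda_K^{\mathsf T}$ is a stress of the clique on $K$ which is nonzero on every edge. So adding an edge that completes a $K_s$ does not change the motions. This is Kalai's argument \cite{Kal}. It shows that $\wsat(G,K_s)\ge\rho(|G|)$ for rigid $G$. Together with Lemma \ref{janson} for $|J|=2$, it also gives the following.

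\begin{corollary}\label{rigid}
If $p\ge n^{-1/s-o(1)}$, then whp $\G(n,p)$ is rigid and $\wsat(\G(n,p),K_s)\ge\rho(n)$.
\end{corollary}

Finally, $[a,b]$ denotes a geodesic from $a$ to $b$ in a connected graph. The graph is {\sl $\delta$-slim} if every vertex on a side of a geodesic triangle is within distance $\delta$ of the union of the other two sides.

\begin{theorem}[see Chapter III.H.1 of \cite{BH}]\label{hyp}
Let $\delta\ge1$ and $(a|b)_c=\frac12(\dist(a,c)+\dist(b,c)-\dist(a,b))$. In a $\delta$-slim graph, the following hold.
\begin{enumerate}
\item[\rm(i)] $(a|b)_o\ge\min\{(a|c)_o,(b|c)_o\}-O(\delta)$ for all $a,b,c,o$.
\item[\rm(ii)] $\dist(c,[a,b])\le(a|b)_c+O(\delta)$ for all $a,b,c$.
\item[\rm(iii)] If $a,b$ are adjacent, then vertices of $[o,a]$ and $[o,b]$ equally far from $o$ are at distance $O(\delta)$.
\end{enumerate}
Conversely, a connected graph satisfying {\rm(i)} is $O(\delta)$-slim.
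\end{theorem}

\section{The structure of stable graphs}\label{structure}

In this section and the next, $G$ is a rigid graph on a vertex set $V$, and $G$ has the property $\cA_s$. Fix a weakly $K_s$-saturated subgraph with $\rho(|G|)$ edges and an order of adding the other edges. For each added edge, choose an $s$-clique $K$ that it completes, and denote the edge by $e_K$. Let $\cK$ be the ordered family of the chosen cliques, and let $\cK(Z)$ consist of those contained in a subgraph $Z$.

No clique preceding $K$ contains $e_K$, so the stresses $\omega_K$, $K\in\cK$, are linearly independent. By \eqref{rank}, they form a basis of $\mathsf S(G)$. The {\sl expansion} of a stress is the family of cliques having a nonzero coefficient in it. A subgraph $Z$ is {\sl closed} if the expansion of each of its stresses lies in $\cK(Z)$. Clearly, $G$ is closed, and so is an intersection of closed graphs.

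We define subgraphs of $G$ called {\sl blocks} by three rules.
\begin{enumerate}
\item[(B1)] Every $(d+1)$-clique is a block.
\item[(B2)] If $Y_1,Y_2$ are blocks and $Y_1\cap Y_2$ is a $d$-clique, then $Y_1\cup Y_2$ is a block.
\item[(B3)] If $Y'$ is a block, $K\in\cK$, $K-e_K\subseteq Y'$ and $e_K\notin Y'$, then $Y'+e_K$ is a block.
\end{enumerate}
A {\sl block of $Z$} is a block contained in $Z$. By induction, a block $Y$ is rigid in every configuration in which its cliques are in general position, and $|\cK(Y)|\ge e(Y)-\rho(|Y|)$. In every such configuration, the $\omega_K$ with $K\in\cK(Y)$ therefore form a basis of $\mathsf S(Y)$. In particular, blocks are closed.

We first study linear relations between the matrices $\omega_K$. Let $\cX\subseteq\cV\subseteq\R^V$ be given in one of two ways:
\begin{enumerate}
\item[(a)] $\cV=\R^V$, and $\cX$ consists of the functions vanishing on a set $A\subseteq V$;
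\item[(b)] $\cX=\cV=\{g: g(u)+g(v)=2g(w)\}$ for three distinct vertices $u,v,w$.
\end{enumerate}
Take $x$ generic subject to $x^1,\dots,x^d\in\cV$. In case (b), we only consider $s$-sets that miss one of $u,v,w$; these are in general position. A {\sl relation} on a nonempty family $\cF$ of $s$-sets is an identity
\begin{equation}\label{relation}
\sum_{K\in\cF}c_K\langle\lambda_K,f\rangle\langle\lambda_K,g\rangle=0\qquad(f\in\cX,\ g\in\cV)
\end{equation}
with all $c_K\ne0$. A subspace on which the nondegenerate form $\sum c_Kt_K^2$ vanishes has dimension at most $|\cF|/2$. So a relation implies that
\begin{equation}\label{isotropic}
|\cF|\ge2\dim\big\{(\langle\lambda_K,f\rangle)_{K\in\cF}: f\in\cX\big\}.
\end{equation}
A minimal family carrying a relation is a {\sl circuit}, or an {\sl $A$-circuit} in case (a). Every family carrying a relation is a union of circuits. In case (a), the identity \eqref{relation} says that $\sum c_K\omega_K$ vanishes outside $A\times A$. A nonzero affine dependency involves at least $d+2$ points, so in this case
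\begin{equation}\label{foot}
\textstyle\sum c_K\omega_K\ne0\quad\Longrightarrow\quad|V(\cF)\cap A|\ge d+2.
\end{equation}
The premise always holds if $\cF\subseteq\cK$.

\begin{lemma}\label{circuit}
Let $\cF$ be a circuit. In case {\rm(b)}, assume that some member contains $u$ and $v$. If $g\in\cV$ is affine on each member of $\cF$, then it is affine on $V(\cF)$.
\end{lemma}

\begin{proof}
Write $g=b_K+\sum_ia_{K,i}x^i$ on $K$. By genericity, we may take the $c_K$ to be polynomials in $x$ such that \eqref{relation} holds identically on $\cV^d$. Fix $i$ and $h\in\cV$, and replace $x^i$ by $x^i+th$. The new vector $\lambda_K(t)$ is orthogonal to $g+ta_{K,i}h$, so $\langle\lambda_K(t),g\rangle=-ta_{K,i}\langle\lambda_K(t),h\rangle$. Substituting this in \eqref{relation}, dividing by $t$ and letting $t\to0$, we get
$$\sum_{K\in\cF}c_Ka_{K,i}\langle\lambda_K,f\rangle\langle\lambda_K,h\rangle=0\qquad(f\in\cX,\ h\in\cV).$$
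By the minimality of $\cF$, these coefficients are proportional to the $c_K$. So $a_{K,i}$ does not depend on $K$, and after subtracting an affine function we may assume that $g=b_K$ on $K$. In case (b), we then have $g(u)=g(v)=g(w)$. Thus, in both cases, $gh\in\cV$ for all $h\in\cV$. Applying \eqref{relation} to $f$ and $gh$ gives the same identity with the coefficients $c_Kb_K$. Hence $b_K$ does not depend on $K$ either.
\end{proof}

For the generic configuration, define the {\sl deficiency} of $\cF$ by
$$\df(\cF)=|V(\cF)|-d-1-\dim\operatorname{span}\{\lambda_K:K\in\cF\}.$$
Deficiency zero is affine rigidity in the sense of \cite{GGLT}. By Lemma \ref{circuit}, every $A$-circuit has deficiency zero.

The next lemma is related to the clique process of \cite{BBM} and, more closely, to a recent theorem of Dubin and Peled \cite{DP}. They decompose the minimum weakly saturated subgraphs of $K_n$ along separators of size $d$, and the inequality $\sigma\ge0$ below appears in their work for the atoms of the decomposition. We need a statement about arbitrary closed subgraphs of an arbitrary host graph.

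\begin{lemma}\label{blocks}
Let $Z$ be closed. The maximal blocks of $Z$ are induced in $Z$, and any two of them share fewer than $d$ vertices. If $\df(\cF)\le1$ and each member of $\cF$ lies in the vertex set of a maximal block, then this block is the same for all members.
\end{lemma}

\begin{proof}
Let $K_1,\dots,K_m$ be the members of $\cK(Z)$ in order, and obtain $Z_t$ from $Z$ by deleting $e_{K_i}$ for all $i>t$. A stress is nonzero on $e_K$ if $K$ is the last clique of its expansion. Hence $Z_t$ is closed, and $\cK(Z_t)=\{K_1,\dots,K_t\}$. For a nonempty family $\cC$ of blocks, put
$$\sigma(\cC)=|V(\cC)|-d-\sum_{B\in\cC}(|B|-d).$$
Call a family $\cB$ of blocks of $Z_t$ {\sl admissible} if each of $K_1,\dots,K_t$ is contained in a member and $\sigma\ge0$ on all nonempty subfamilies. We establish three properties of such a family.

First, suppose that each member of $\cF$ lies in the vertex set of a member of $\cB$. Let $\cC$ consist of all members of $\cB$ arising in this way, and let $W=V(\cF)$. The span of the $\lambda_K$ has dimension at most $\sum_{B\in\cC}(|V(B)\cap W|-d-1)$. Also, $\sum_{B\in\cC}|V(B)\cap W|-|W|\le\sum_{B\in\cC}|B|-|V(\cC)|$. Hence
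\begin{equation}\label{deficiency}
\df(\cF)\ge|\cC|-1+\sigma(\cC).
\end{equation}

Second, let $\cC\subseteq\cB$ satisfy $\sigma(\cC)=0$, and let $W=V(\cC)$. We claim that
\begin{equation}\label{split}
\mathsf S(Z_t[W])=\sum_{B\in\cC}\mathsf S(B).
\end{equation}
Otherwise, the expansion of a stress of $Z_t[W]$ has a clique contained in some $B\in\cB\setminus\cC$. This clique belongs to a $W$-circuit in $\cK(Z_t)$, which lies in $V(B)$ by \eqref{deficiency}. Then $|V(B)\cap W|\ge d+2$ by \eqref{foot}, so $\sigma(\cC\cup\{B\})<0$, a contradiction. Since blocks are rigid, the case $|\cC|=1$ of \eqref{split} shows that the members of $\cB$ are induced in $Z_t$.

Third, let $\cC\subseteq\cB$ be minimal subject to $|\cC|\ge2$ and $\sigma(\cC)=0$. We claim that $\cC$ consists of two blocks intersecting in a $d$-clique. Let $W=V(\cC)$, let $F$ be the union of the members of $\cC$, and let $\overline F$ be the union of the complete graphs on their vertex sets. By \eqref{rank} and \eqref{split},
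\begin{equation}\label{count}
\rho(|W|)\ge e(F)-\sum_{B\in\cC}\big(e(B)-\rho(|B|)\big)\ge e(\overline F)-\sum_{B\in\cC}\binom{|B|-d}{2}.
\end{equation}
The second inequality holds because $\sum e(B)-e(F)\le\sum\binom{|B|}2-e(\overline F)$. For $y\in W$, let $\cC_y$ consist of the members containing $y$. The degree of $y$ in $\overline F$ is $d-1+\sigma(\cC_y)+\sum_{B\in\cC_y}(|B|-d)$. Summing over $y$, we see that twice the right-hand side of \eqref{count} equals
$$(d-1)|W|+(d+1)(|W|-d)+\sum_y\sigma(\cC_y)=2\rho(|W|)+\sum_y\sigma(\cC_y).$$
So all $\sigma(\cC_y)$ vanish and equality holds throughout \eqref{count}. By minimality, each vertex of $W$ lies in one member of $\cC$ or in all of them. Now $\sigma(\cC)=0$ means that exactly $d$ vertices lie in all members, and minimality gives $|\cC|=2$. Equality in \eqref{count} shows that both members contain all edges between these $d$ vertices, as claimed.

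We now construct an admissible family, starting with $t=0$ and $\cB=\varnothing$. Whenever two members intersect in a $d$-clique, replace them by their union. This preserves admissibility. When no such pair exists, $\sigma\ge1$ on all subfamilies of size at least two. If some $(d+1)$-clique of $Z_t$ is then contained in no member, add it to $\cB$. This also preserves admissibility, as the members are induced. When neither step applies, distinct members share fewer than $d$ vertices. Hence the two $(d+1)$-cliques of $K_{t+1}-e_{K_{t+1}}$ lie in the same member. Add $e_{K_{t+1}}$ to that member and increase $t$.

The procedure ends when $t=m$ and neither step applies. By induction on (B1)--(B3), every block of $Z$ then lies in a member of $\cB$. So $\cB$ is the family of maximal blocks, and the last assertion follows from \eqref{deficiency}.
\end{proof}

Call $R\subseteq G$ {\sl solid} if every closed graph containing $R$ has a block containing $R$. Blocks are solid.

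\begin{corollary}\label{solid}
\begin{enumerate}
\item[\rm(i)] The union of two solid graphs sharing at least $d$ vertices is solid. A solid graph remains solid if edges of $G$ between its vertices are added.
\item[\rm(ii)] If $\cF\subseteq\cK$ and $\df(\cF)\le1$, then the union of the cliques in $\cF$ is solid.
\item[\rm(iii)] Let $Y$ be closed and let $Y[K]$ be an $s$-clique minus an edge $uv$. If $R\subseteq Y$ is solid and contains $u$ and $v$, then $R\cup Y[K]$ is solid.
\end{enumerate}
\end{corollary}

\begin{proof}
Parts (i) and (ii) are immediate from Lemma \ref{blocks}. For (iii), let $Z\supseteq R\cup Y[K]$ be closed. We may assume that $Z\subseteq Y$. The graph $Y[K]$ is a block by (B2). Let $B\supseteq R$ and $B'\supseteq Y[K]$ be maximal blocks of $Z$. As $B$ is rigid, $B+uv$ has a stress that is nonzero on $uv$. It is a nonzero multiple of $\omega_K$ plus a stress of $Z$. So $K$ belongs to a $V(B)$-circuit in $\cK(Z)\cup\{K\}$. This circuit lies in $V(B')$ by Lemma \ref{blocks}. The corresponding matrix is nonzero on $uv$, so \eqref{foot} gives $B=B'$.
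\end{proof}

For an integer $\beta\ge1$, call a graph $Z$ {\sl $\beta$-dense} if $e(Z)\ge s|Z|-\beta$. When $s=3$, we also require that $Z$ is connected and has a sequence of triangles, each with an edge in no earlier one, which covers all but at most $\beta$ edges of $Z$ at least twice.

Given $R_0\subseteq G$, define a {\sl closing sequence} $R_0\subset R_1\subset\cdots$ as follows. If $R_i$ is not closed, choose a stress of $R_i$ whose expansion is not contained in $R_i$, and add all cliques of the expansion to get $R_{i+1}$. The sequence ends with a closed graph, and it stays inside every closed graph containing $R_0$. The next lemma is the source of the exponent $1/s$.

\begin{lemma}\label{closing}
If $R_0$ is connected, then every $R_i$ is $\beta$-dense with $\beta=s|R_0|+e(R_0)$.
\end{lemma}

\begin{proof}
Let $\cF$ be the expansion added to $R_i$, let $A=V(R_i)$ and let $X=V(R_{i+1})\setminus A$. The family $\cF$ is a union of $A$-circuits. By Lemma \ref{circuit} and \eqref{foot}, a function that vanishes on $A$ and is affine on every member of $\cF$ vanishes on $X$. This has two consequences. First, a motion is affine on each clique, so a motion of $R_{i+1}$ is determined by its restriction to $R_i$. Second, the members of $\cF$ that meet $X$ carry a relation, so by \eqref{isotropic} there are at least $2|X|$ of them.

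By induction, the motions of $R_i$ form a space of dimension at most $d|R_0|$, and $|\cK(R_i)|\ge2(|R_i|-|R_0|)$. Now \eqref{rank} gives $e(R_i)\ge(d+2)(|R_i|-|R_0|)$. Finally, the chosen stress vanishes on every edge of $R_{i+1}$ outside $R_i$, so each such edge lies in at least two members of $\cF$. This gives the additional condition for $s=3$.
\end{proof}

\section{A local-to-global principle}\label{local}

Let $\kappa$ be an integer which is sufficiently large in terms of $s$, and put
$$L=\kappa^4,\qquad\ell=L^4,\qquad\delta=\ell^2,\qquad r=\delta^5,\qquad M=r^5.$$
A graph is {\sl small} if it has at most $M$ vertices. We say that $G$ is {\sl $\kappa$-sparse} if every small subgraph $Z$ satisfies $e(Z)\le2s|Z|$ and every small $\beta$-dense subgraph has at most $\kappa\beta$ vertices. Put $\beta_0=\binom{s+1}2+1$.

\begin{theorem}\label{deterministic}
Let $G$ be a rigid $\kappa$-sparse graph having $\cA_s$. Suppose that each of the sets $K,K'$ induces an $s$-clique minus the same edge $uv$. Then $K\cup K'$ lies in the vertex set of a small $\beta_0$-dense subgraph of $G$.
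\end{theorem}

The difficulty is to make the subgraph small. We attach a metric space to each block and show, by induction on (B1)--(B3), that it is slim. Each step of the induction worsens the constants, and sparsity restores them.

For the rest of the section, $G$ is $\kappa$-sparse. A subgraph $R$ of a block $Y$ is {\sl tame in $Y$} if it is solid and lies in a small block of $Y$. Its closing sequence stays in that small block, so Lemma \ref{closing} gives the following.
\begin{enumerate}
\item[(F1)] If $R$ is tame in $Y$, then it lies in a block of $Y$ with $O(\kappa|R|)$ vertices.
\end{enumerate}
For a block $Y$, let $\Gamma(Y)$ be the graph whose vertices, called {\sl nodes}, are the blocks of $Y$ with at most $L$ vertices. Two nodes are adjacent if they contain a common $d$-clique. If $Z$ is a block of $Y$, then $\Gamma(Z)$ is an induced subgraph of $\Gamma(Y)$. A small block $Z$ is $4s$-degenerate, so it has $O(|Z|)$ cliques. This yields our second fact.
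\begin{enumerate}
\item[(F2)] If $Z$ is a small block, then every independent set of $\Gamma(Z)$ has $O(|Z|)$ nodes. In particular, $\Gamma(Z)$ has diameter $O(|Z|)$ if it is connected.
\end{enumerate}
Let $\Gamma_y(Y)$ be the subgraph induced by the nodes containing the vertex $y$. For a set $\cC$ of nodes, write $Y[\cC]=Y[V(\cC)]$. If $\cC$ is connected, then $Y[\cC]$ is rigid and solid. We call $Y$ {\sl good} if it has the following properties.
\begin{enumerate}
\item[(P1)] Every clique of $Y$ with at most $d+1$ vertices is contained in a node. The graphs $\Gamma(Y)$ and $\Gamma_y(Y)$, $y\in V(Y)$, are connected. The cycle space of $\Gamma(Y)$ over $\mathbb F_2$ is generated by cycles of length at most $\ell$.
\item[(P2)] $\Gamma(Y)$ is $\delta$-slim, and every geodesic with both ends in some $\Gamma_y(Y)$ stays within distance $\delta$ of $\Gamma_y(Y)$.
\item[(P3)] $Y[\cC]$ is tame in $Y$ for every connected set $\cC$ of at most $r$ nodes.
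\end{enumerate}

\begin{lemma}\label{nonedge}
Let $Y$ be a block all of whose blocks, including $Y$, are good. Suppose that the node $o=Y[K]$ is an $s$-clique minus an edge $uv$.
\begin{enumerate}
\item[\rm(i)] Every geodesic with one end in $\Gamma_u(Y)$ and the other in $\Gamma_v(Y)$ has a node within distance $2\delta^2$ of $o$.
\item[\rm(ii)] Every common neighbor $w$ of $u$ and $v$ in $Y$ lies in a node $o_w\supseteq o$ with $O(\kappa^2)$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $[a,b]$ is a counterexample, where $u\in a$ and $v\in b$. Let $c$ be the node of $[o,a]$ at distance $\delta^2$ from $o$. It is farther than $\delta$ from $[a,b]$, so it is within distance $\delta$ of $[o,b]$. By (P2), paths of length at most $2\delta$ join $c$ to $\Gamma_u(Y)$ and to $\Gamma_v(Y)$. Let $R$ be the union of their nodes. By Corollary \ref{solid}(iii) and (P3), $R\cup o$ is tame. By (F1) and (F2), $\dist(o,c)=O(\kappa L\delta)<\delta^2$, a contradiction.

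(ii) We may assume that $w\notin K$. Apply (i) to a geodesic between nodes containing the edges $uw$ and $vw$. By (P2), some node containing $w$ is within distance $3\delta^2$ of $o$. By (P3), a small block $Z$ of $Y$ contains $o+uw+vw$. In view of (F1), it suffices to find a solid subgraph of $Z$ with $O(\kappa)$ vertices that contains $o$ and $w$. If $d=1$, then $o+uw+vw$ is solid by Corollary \ref{solid}(i). So let $d\ge2$.

Pass to the setting (b), in which $x(w)$ is the midpoint of $x(u)$ and $x(v)$. Since $uv\notin Z$, the cliques of $Z$ are in general position. Let $\mu$ be the affine dependency with entries $1,1,-2$ at $u,v,w$. For a suitable scalar $\alpha$, the matrix $\omega_K-\alpha\mu\mu^{\mathsf T}$ is a stress of $Z$, and hence a combination of the stresses of $\cK(Z)$. As $\mu$ is orthogonal to $\cV$, there is a circuit $\cF=\cF'\cup\{K\}$ with $\cF'\subseteq\cK(Z)$. We have $w\in V(\cF')$. Otherwise \eqref{relation} would give $\sum_{J\in\cF}c_J\omega_J=0$, although only $\omega_K$ is nonzero on $uv$.

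Let $W=V(\cF)$. By Lemma \ref{circuit}, the $\lambda_J$ with $J\in\cF$ have rank $|W|-d-2$ as functionals on $\cV$. So $|\cF|\ge2(|W|-d-2)$ by \eqref{isotropic}. Taking $f=g$ in \eqref{relation}, we see that a function in $\cV$ which is affine on all members of $\cF'$ is affine on $K$. Hence $\cF'$ has the same rank, and $K\setminus\{u,v\}\subseteq V(\cF')$. The rank cannot decrease when we return to the generic configuration, so $\df(\cF')\le1$.

Let $F$ be the union of the cliques in $\cF'$. By Corollary \ref{solid}, $F\cup o$ is solid. The motions of $F$ form a space of dimension at most $d(d+2)$, so \eqref{rank} gives $e(F)\ge s|F|-O(1)$. Since $F$ is small and $s\ge4$, sparsity gives $|F|=O(\kappa)$.
\end{proof}

\begin{lemma}\label{good}
Every block is good.
\end{lemma}

\begin{proof}
We use induction on the number of edges. A $(d+1)$-clique is clearly good. Let $Y$ be obtained by (B2) or (B3), and assume that all its other blocks are good. Write $\Gamma=\Gamma(Y)$ and $\Gamma_y=\Gamma_y(Y)$.

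\medskip\noindent{\bf Step 1: comparison with the smaller blocks.}
We find a subgraph $\Gamma^-$ of $\Gamma$ and a node $o$ of $\Gamma^-$ with the following properties. The nodes of $\Gamma^-$ are called {\sl old}, and the others {\sl new}.
\begin{enumerate}
\item[(C1)] $\Gamma^-$ and its subgraphs $\Gamma^-\cap\Gamma_y$ satisfy (P2) and the last two sentences of (P1). Every clique of $Y$ with at most $d+1$ vertices is contained in a node of $\Gamma$.
\item[(C2)] A new node containing a vertex $y$ has an old neighbor containing $y$.
\item[(C3)] An old node incident with an edge outside $\Gamma^-$ is within distance $L^3$ of $o$ in $\Gamma^-$.
\item[(C4)] $Y[\cC]$ is tame in $Y$ for every connected set $\cC$ of at most $\delta^2$ nodes.
\end{enumerate}

{\sl Case 1: $Y=Y_1\cup Y_2$, where $S=Y_1\cap Y_2$ is a $d$-clique.}
We claim that a block $Z$ of $Y$ which lies in neither $Y_i$ contains $S$ and meets each $Y_i$ in a block. We use induction on the construction of $Z$. Every clique lies in one of the $Y_i$, which settles (B1) and (B3). Let $Z=Z'\cup Z''$, where $T=Z'\cap Z''$ is a $d$-clique, say in $Y_1$. If $T=S$, then each of $Z',Z''$ meets each $Y_i$ in $S$ or in a block containing $S$, and the claim follows. If $T\ne S$, then neither $Z'$ nor $Z''$ lies in $Y_2$, and they cannot both contain $S$. So one of them lies in $Y_1$, and the claim follows from the induction hypothesis for the other.

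Choose nodes $o_i\supseteq S$ of $\Gamma(Y_i)$. Let $\Gamma^-$ consist of $\Gamma(Y_1)$, $\Gamma(Y_2)$ and the bridge $o_1o_2$, and let $o=o_1$. Then (C1) is clear, and (C2) and (C3) follow from the claim. In (C4), we may assume that $\cC$ lies in neither $\Gamma(Y_i)$. Replace each new node $Z\in\cC$ by $Z\cap Y_1$ and $Z\cap Y_2$, and add $o_1,o_2$. This gives a connected set in each $\Gamma(Y_i)$. By (P3) and (F1), the graph it induces lies in a block of $Y_i$ with $O(\kappa L\delta^2)$ vertices. These two blocks intersect in $S$, so their union is a small block containing $Y[\cC]$.

\smallskip
{\sl Case 2: $Y=Y'+e$, where $e=uv=e_K$.}
Let $\Gamma^-=\Gamma(Y')$ and $o=K-e$, and take the nodes $o_w$ given by Lemma \ref{nonedge} for $Y'$. Let $Q$ be a clique of $Y$ which contains $e$ and has at most $d+1$ vertices. The nodes $o$ and $o_w$, $w\in V(Q)\setminus\{u,v\}$, are pairwise adjacent. By (P3) and (F1), $(Q-e)\cup o$ lies in a block of $Y'$ with $O(\kappa^3)$ vertices. Adding $e$ gives a node containing $Q$, which proves (C1).

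Every vertex $y$ of a node lies in a $(d+1)$-clique of that node, and hence in a $d$-clique of it that avoids the edge $e$. This $d$-clique is contained in an old node, which proves (C2).

Now let $Z$ be a new node. Let $N$ be the set of vertices of $o$ and of all $o_w$, where $w\in V(Z)$ is a common neighbor of $u$ and $v$ in $Y'$. Then $|N|\le L^2$, and $Y'[N]$ is tame in $Y'$ by (P3). We claim that $Y'[V(Z')\cup N]$ is tame in $Y'$ for every block $Z'$ of $Z$ containing $e$. Observe that, once this is known for $Z'$, (F1), (F2) and (P1) imply that
\begin{equation}\label{near}
\begin{array}{c}
\text{every vertex and every $d$-clique of $Z'-e$ lies in an old node}\\
\text{at distance less than $L^3$ from $o$ in $\Gamma^-$.}
\end{array}
\end{equation}
We prove the claim by induction on the construction of $Z'$. In (B1), we have $V(Z')\subseteq N$. In (B3), nothing changes if the added edge is not $e$. If it is $e$, then $Z'-e$ is an old node containing $o$, and (P3) applies. In (B2), let $Z'=Z_1\cup Z_2$ with $e\in Z_1$. Either $e\in Z_2$, or $Z_2$ is an old node containing a $d$-clique of $Z_1-e$. In both cases, $Y'[V(Z')\cup N]$ is solid by Corollary \ref{solid}(i). By \eqref{near} for the smaller blocks, each of its vertices lies in an old node within distance $L^3$ of $o$ in $\Gamma^-$. So its vertices are covered by a connected set of at most $r$ old nodes, and (P3) proves the claim. Taking $Z'=Z$ in \eqref{near} gives (C3).

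In (C4), if all nodes of $\cC$ are old and $\{u,v\}\not\subseteq V(\cC)$, then we apply (P3) for $Y'$ directly. Otherwise, each vertex of $V(\cC)$ lies in an old node within distance $4\delta^2$ of $o$ in $\Gamma^-$. This follows from (C3) and \eqref{near} if $\cC$ has a new node, and from Lemma \ref{nonedge}(i) if it has none. Since $4L\delta^4<r$, (P3) gives a small block of $Y'$ containing $Y'[V(\cC)]\cup o$. Adding $e$ to it proves (C4).

\medskip\noindent{\bf Step 2: the property (P1).}
By (C1) and (C2), only the cycle space needs attention. Take a breadth-first tree of $\Gamma^-$ rooted at $o$, and attach the new nodes to it as leaves. The fundamental cycle of an edge of $\Gamma^-$ lies in $\Gamma^-$. By (C3), every other fundamental cycle has length at most $2L^3+3\le\ell$. Thus (P1) now holds for all blocks of $Y$, including $Y$.

\medskip\noindent{\bf Step 3: the property (P2).}
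Let $h$ be the least integer such that (P2) holds for $\Gamma$ with $h$ in place of $\delta$. By (C3), the distances between two old nodes in $\Gamma$ and in $\Gamma^-$ differ by at most $2L^3$. By (C2), Theorem \ref{hyp}(i) and its converse, $\Gamma$ is $O(\delta)$-slim. Let $c$ lie on a geodesic of $\Gamma$ with ends $a,b\in\Gamma_y$. Move these three nodes to old ones using (C2), keeping $a,b\in\Gamma_y$. Then $(a|b)_c=O(L^3)$ in $\Gamma^-$, so $c$ is within distance $O(\delta)$ of $\Gamma_y$ by Theorem \ref{hyp}(ii) and (C1). Hence $h=O(\delta)$.

Suppose that $h>\delta$. We adapt the usual proof that a linear isoperimetric inequality implies slimness; see \cite[Chapter III.H.2]{BH}. By the choice of $h$, some node $c$ on a geodesic $P$ is at distance exactly $h$ from a set $D$ containing both ends of $P$. Here $D$ is either some $\Gamma_y$ or the union of the other two sides of a geodesic triangle. Call a walk {\sl remote} if all its nodes are at distance at least $h$ from $c$. Follow $P$ from $c$ in both directions, for $2h$ steps or until it ends, to reach nodes $a$ and $b$. They are joined to some $a',b'\in D$ by remote paths of length at most $h$.

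We claim that there is a block $Z$ of $Y$ with $O(\kappa Lh)$ vertices such that $\Gamma(Z)$ contains the segment of $P$ from $a$ to $b$ and a remote walk from $a$ to $b$. If $D=\Gamma_y$, apply (C4) and (F1) to the segment and the two paths, and join $a'$ to $b'$ inside $\Gamma_y(Z)$. In the other case, by (C4) and (F1) it suffices to join $a'$ to $b'$ by a remote walk of length $O(h)$. Note that $\dist(a',b')\le6h$. Let $q$ be the corner opposite to $P$. If $a',b'$ lie on the same side or $\dist(a',q)\le8h$, then we walk inside $D$. Otherwise, walk $8h$ steps from $a'$ along its side towards $q$. The node reached is at distance at least $2h$ from $[a',b']$ and at least $5h$ from $c$. So a remote path of length at most $h$ takes us to the side containing $b'$, along which we return to $b'$. This proves the claim.

Let $\gamma$ be the closed walk formed by the segment and the remote walk. For an integer $t$ with $h/2\le t<h$, let $E_t$ be the set of edges of $\Gamma(Z)$ whose ends are at distances $t$ and $t+1$ from $c$ in $\Gamma$. This is an edge cut of $\Gamma(Z)$. The walk $\gamma$ crosses it exactly twice, in edges $f_1,f_2$ of $P$ which are at distance $2t\ge h$ from each other. Link two edges of $E_t$ if they lie on a common cycle of $\Gamma(Z)$ of length at most $\ell$, and let $E'$ be the component of $f_1$ under these links. Each such cycle meets $E'$ in an even number of edges. By (P1), so does $\gamma$, and thus $f_2\in E'$.

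Following a chain of links from $f_1$ to $f_2$, we find $\Omega(h/\ell)$ pairwise nonadjacent nodes of $\Gamma(Z)$ at distance $t$ from $c$. Taking all even $t$, we obtain an independent set of size $\Omega(h^2/\ell)$. By (F2), $h=O(\kappa L\ell)<\delta$. This contradiction proves (P2).

\medskip\noindent{\bf Step 4: expansions stay nearby.}
Say that $A\subseteq V(Y)$ has {\sl radius at most $t$} if every $y\in A$ lies in a node $n_y$ within distance $t$ of a fixed node $q$. We prove the following statement.
\begin{enumerate}
\item[$(*)$] If $|A|\le M$ and $A$ has radius at most $t$, where $t\ge\delta$, then the expansions of all stresses of $Y[A]$ lie in a set of $O(|A|t^2\kappa L\delta)$ vertices of radius at most $t+\delta^2$.
\end{enumerate}
We first select connected sets of $O(\delta)$ nodes, called {\sl pieces}. Fix a geodesic $P_a$ from $q$ to each node $a$. For every edge $yz$ of $Y[A]$, take a geodesic $g_0\dots g_m$ from $n_y$ to $n_z$. It has length at most $2t$ and stays within distance $t+\delta$ of $q$. Some node contains both $y$ and $z$, so by (P2) each $g_j$ is within distance $2\delta$ of $\Gamma_y$ or $\Gamma_z$. Let $g_k$ be the last one within distance $2\delta$ of $\Gamma_y$. By (P2) again, $g_0,\dots,g_k$ are within distance $3\delta$ of $\Gamma_y$, and $g_k,\dots,g_m$ are within distance $3\delta$ of $\Gamma_z$. Choose corresponding shortest paths and call them {\sl spurs}. Thus $g_k$ has two spurs. The pieces for $yz$ are:
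\begin{itemize}
\item the edges of the paths $P_{g_j}$;
\item for each $j<m$, the $O(t)$ closed walks of length $O(\delta)$ into which the strip between $P_{g_j}$ and $P_{g_{j+1}}$ is cut by the paths given by Theorem \ref{hyp}(iii);
\item the union of the spurs at any one or any two consecutive nodes $g_j$.
\end{itemize}
Since $e(Y[A])=O(|A|)$, there are $O(|A|t^2)$ pieces in total. All of them are within distance $t+O(\delta)$ of $q$. We claim that
\begin{equation}\label{pieces}
\mathsf S(Y[A])\subseteq\sum_{\text{pieces }\cC}\mathsf S(Y[\cC]).
\end{equation}

Let $\phi\in\R^{E(Y)}$ be orthogonal to the right-hand side. Then, for each piece $\cC$, the restriction of $\phi$ has a preimage under the rigidity map of $Y[\cC]$. Call such a preimage a {\sl solution}. Nodes and the graphs $Y[\cC]$ are rigid, so a solution on the vertex set of one node of $\cC$ extends uniquely to a solution on $Y[\cC]$. We can therefore continue solutions from node to node, and continuation around a closed walk inside a piece returns the initial solution.

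Assuming that $Y[A]$ has an edge, fix a solution on $q$. For each non-isolated vertex $y$ of $Y[A]$, let $f(y)$ be the value at $y$ of its continuation along $P_{n_y}$. Consider an edge $yz$. By the pieces of the second kind, continuing along $P_{g_j}$ and then to $g_{j+1}$ is the same as continuing along $P_{g_{j+1}}$. By the pieces of the third kind, continuing along $P_{g_j}$ and its spur to $\Gamma_y$ then gives the value $f(y)$ at $y$ for every $j\le k$. The same holds for $z$ and $j\ge k$. Taking $j=k$, we see that $f(y)$ and $f(z)$ are values of one solution on a piece. Hence $\langle f(y)-f(z),x(y)-x(z)\rangle=\phi(yz)$. So $\phi$ is orthogonal to $\mathsf S(Y[A])$, which proves \eqref{pieces}.

By (C4) and (F1), each $Y[\cC]$ in \eqref{pieces} lies in a block of $Y$ with $O(\kappa L\delta)$ vertices. This block is closed, and by (F2) its vertex set has radius at most $t+O(\kappa L\delta)\le t+\delta^2$. This proves $(*)$.

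\medskip\noindent{\bf Step 5: the property (P3).}
Let $\cC$ be a connected set of at most $r$ nodes, and take $q\in\cC$. Consider a closing sequence of $R_0=Y[\cC]$. It stays in $Y$. We show by induction that $R_i$ is small and that $V(R_i)$ has radius at most $t_i=r+i\delta^2$. This is clear for $i=0$. If it holds for $i$, then Lemma \ref{closing} and sparsity show that $R_i$ has $O(\kappa Lr)$ vertices and edges. Every step adds an edge, so $i=O(\kappa Lr)$. By $(*)$, $V(R_{i+1})$ has radius at most $t_{i+1}$, and
$$|R_{i+1}|=O(\kappa Lr\cdot t_i^2\cdot\kappa L\delta)=O(\kappa^4L^4\delta^5r^3)=O(L^5r^4)<M.$$
Thus the last graph of the sequence is small and closed. As $R_0$ is solid, it lies in a block of this graph, and (P3) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deterministic}]
If $K=K'$, then $G[K]$ is $\beta_0$-dense. Let $K\ne K'$. By Corollary \ref{solid}(iii), $G[K]$ and $G[K']$ are nodes of a common block. By Lemma \ref{good} and Lemma \ref{nonedge}(i), they are at distance at most $2\delta^2$. By (P3), they lie in a small block $Z$.

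For a suitable $\alpha\ne0$, the matrix $\omega_K-\alpha\omega_{K'}$ is a stress of $Z$. Let $\cF$ consist of its expansion together with $K$ and $K'$, and let $W=V(\cF)\subseteq V(Z)$. The matrices $\omega_J$ with $J\in\cF\setminus\{K\}$ are independent, so $\cF$ is a $\varnothing$-circuit. By Lemma \ref{circuit} and \eqref{isotropic}, $|\cF|\ge2(|W|-d-1)$. Let $F$ be the union of the complete graphs on the members of $\cF$. Every motion of $F$ is affine on $W$ and trivial on $K$, so $F$ is rigid. Therefore,
$$e(F-uv)\ge\rho(|W|)+(|\cF|-1)-1\ge s|W|-\beta_0.$$
Every edge of $F$ which is inside neither $K$ nor $K'$ lies in at least two cliques of the expansion. So $F-uv$ is a small $\beta_0$-dense subgraph of $G$.
\end{proof}

\section{A lower bound on the threshold}\label{lower}

In this section, we apply Theorem \ref{deterministic} to the random graph.

\begin{theorem}\label{thm-lower}
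There are absolute constants $c,C>0$ such that the following holds for every fixed $s\ge3$. If $s=3$ and $p\le cn^{-1/3}$, or if $s\ge4$ and $p\le n^{-1/s}(\ln n)^{-C}$, then whp $\G(n,p)$ does not have the property $\cA_s$.
\end{theorem}

For $s=3$, we need the following estimate, whose proof is given in Appendix \ref{appendix}.

\begin{lemma}\label{surfaces}
Let $s=3$. There is a constant $C_0\ge1$ such that, for all $j\ge2$, $\beta\ge1$ and $k\ge0$, there are at most $C_0^{\,j}j^{C_0(\beta+k)}$ nonisomorphic $\beta$-dense graphs with $j$ vertices and $3j-\beta+k$ edges.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm-lower}]
Let $\kappa=\lceil2\log_2n\rceil$, so that $M=\kappa^{800}$. Put $p_0=(2C_0n)^{-1/3}$ if $s=3$, and $p_0=n^{-1/s}/(2M^2)$ if $s\ge4$. We show that $\cA_s$ fails whp for $p\le p_0$. It suffices to treat the range $p_0/\ln n\le p\le p_0$. Indeed, failure at $p_0$ implies that $p_0=O(r_s)$, and then Theorem \ref{exists} covers all smaller $p$.

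Let $G\sim\G(n,p)$. For $2\le j\le M$, let $X_{j,\beta}$ count the $j$-sets that are vertex sets of $\beta$-dense subgraphs of $G$. If $s\ge4$, then $\mathbb E[X_{j,\beta}]\le n^j(M^2p)^{sj-\beta}$. If $s=3$, then Lemma \ref{surfaces} gives
$$\mathbb E[X_{j,\beta}]\le\sum_{k\ge0}(C_0n)^jM^{C_0(\beta+k)}p^{3j-\beta+k}.$$
In both cases, for large $n$,
\begin{equation}\label{moment}
\mathbb E[X_{j,\beta}]\le2^{1-j}\big(M^{C_0}/p\big)^\beta.
\end{equation}
Since $M^{C_0}/p\le n$, the sum of \eqref{moment} over all $\beta\ge1$ and $j>\kappa\beta$ is $O(1/n)$. The probability that some small subgraph $Z$ has more than $2s|Z|$ edges is at most $\sum_{j\ge1}n^j(M^2p)^{2sj}=o(1)$. So whp $G$ is $\kappa$-sparse. It is also rigid whp, by Corollary \ref{rigid}.

Let $I$ be the number of $s$-sets inducing an $s$-clique minus an edge. By the standard second moment argument, whp $I=\Theta(n^sp^{\binom s2-1})=n^{\beta_0/s+o(1)}$. By the Cauchy--Schwarz inequality, at least $I^2/n^2$ ordered pairs of these sets have the same missing edge. On the other hand, \eqref{moment} and Markov's inequality show that whp $\sum_jX_{j,\beta_0}\le n^{\beta_0/s+o(1)}$.

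If all these events occur and $G$ has $\cA_s$, then Theorem \ref{deterministic} yields
$$n^{2\beta_0/s-2-o(1)}\le M^{2s}\sum_jX_{j,\beta_0}\le n^{\beta_0/s+o(1)}.$$
This is impossible for large $n$, because $\beta_0/s=(s+1)/2+1/s>2$.
\end{proof}

\section{An upper bound on the threshold}\label{upper}

The construction in \cite{BMTZ} attaches all vertices directly to the common neighborhood of a $d$-clique. We attach vertices in a similar way, but to the neighborhood of a single vertex, which we treat by induction on $s$. Call a graph {\sl $d$-constructible} if its vertices can be ordered so that the first $d$ form a clique and every later one is completely joined to a $d$-clique of earlier ones.

\begin{lemma}\label{constructible}
Let $d\ge2$ and $\varepsilon>0$ be fixed, and let $mp^d\ge1+\varepsilon$. Then $\G(m,p)$ is $d$-constructible with probability $1-\exp(-\Omega(\ln^2m))$.
\end{lemma}

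\begin{proof}
The property is increasing. So it suffices to consider the union of independent graphs $G_1\sim\G(m,p_1)$ and $G_2\sim\G(m,p_2)$, where $mp_1^d=1+\varepsilon/2$ and $p_2=\Theta(p_1)$. Set aside $\lfloor m/\ln m\rfloor$ vertices and split them evenly into $\lceil\ln^2m\rceil$ parts. By Lemma \ref{janson}, with the required probability each part contains a $d$-clique of $G_1$. Call these cliques {\sl roots}, order the vertices of each, and put them in a queue. The vertices that were not set aside are initially {\sl unused}.

Let $D$ be a large constant. At each step, remove a clique $S=(y_1,\dots,y_d)$ from the queue, and test for every unused vertex $y$ whether it is completely joined to $S$ in $G_1$. All successful vertices become used. For $D$ of them, or for all if there are fewer, put $(y_2,\dots,y_d,y)$ in the queue. Stop when the queue is empty or at least $m/\ln m$ vertices are used.

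The tested cliques are distinct, and each vertex lies in $O(1)$ of them. Given the history, the tests of different unused vertices are independent. For such a vertex, let $E$ be the event that the current test succeeds. Let $E_1$ be the event that all its earlier tests with cliques disjoint from $S$ failed, and let $E_2$ be the event that its other earlier tests failed. As in \cite{BS}, Harris's inequality gives
$$\mathbb P[E\mid E_1\cap E_2]\ge\mathbb P[E]\,\mathbb P[E_2\mid E\cap E_1]\ge p_1^d\,\mathbb P[E_2\mid E]=p_1^d(1-O(p_1)).$$
For large $D$, the process therefore dominates a fixed supercritical branching process with $\lceil\ln^2m\rceil$ ancestors until it stops. So the probability that the queue empties first is $\exp(-\Omega(\ln^2m))$.

Otherwise, some root and the used vertices descending from it form a set $T$ of size $\Omega(m/\ln^3m)$ which induces a $d$-constructible graph. Since $d\ge2$, we have $|T|p_2^{(d+1)/2}\ge m^{1/5}$. By Lemma \ref{janson}, with the required probability every other vertex is completely joined in $G_2$ to a $d$-clique in $T$.
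\end{proof}

\begin{theorem}\label{thm-upper}
Let $s\ge3$ and $\varepsilon>0$ be fixed. If $p\ge(1+\varepsilon)n^{-1/s}$, then whp $\G(n,p)$ has the property $\cA_s$.
\end{theorem}

\begin{proof}
We use induction on $s$, the base being Theorem \ref{triangle}. Let $s\ge4$ and $G\sim\G(n,p)$. By Corollary \ref{rigid}, it suffices to find a weakly $K_s$-saturated subgraph with $\rho(n)$ edges. Fix a vertex $z$ and let $N$ be its neighborhood. Let $U=V(G)\setminus(N\cup\{z\})$, and for $y\in U$ let $N_y$ be the set of neighbors of $y$ in $N$. By Chernoff's inequality, whp $|N|=(1+o(1))np$ and $|N_y|=(1+o(1))np^2$ for all $y\in U$. These sets are independent of the edges inside $N$. The following statements hold whp.
\begin{enumerate}
\item[(i)] $G[N]$ has a weakly $K_{s-1}$-saturated subgraph $H'$ with $(d-1)|N|-\binom d2$ edges. This is the induction hypothesis, since $|N|p^{s-1}\ge(1+\varepsilon)^{s-1}$.
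\item[(ii)] $G[N_y]$ is $d$-constructible for every $y\in U$. This follows from Lemma \ref{constructible} and the union bound, since $|N_y|p^d\ge1+\varepsilon$ and $|N_y|\ge\sqrt n$.
\item[(iii)] Every three vertices have a $d$-clique in their common neighborhood. This follows from Lemma \ref{janson}, since $3+(d-1)/2<s$.
\end{enumerate}
Let $H$ consist of $H'$, all edges at $z$, and the edges from each $y\in U$ to the first $d$ vertices of $N_y$ in the order given by (ii). Then
$$e(H)=(d-1)|N|-\binom d2+|N|+d(n-1-|N|)=\rho(n).$$
We first add the edges inside $N$, following the process in (i) with $z$ adjoined to each clique. Next, for each $y\in U$, we add the edges from $y$ to $N_y$ in the order given by (ii). Each of them completes a $K_s$ with a $d$-clique of earlier vertices. Finally, by (iii) for $y,y',z$, every edge $yy'$ inside $U$ completes a $K_s$ with a $d$-clique in $N_y\cap N_{y'}$. Hence $H$ is weakly $K_s$-saturated in $G$.
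\end{proof}

\appendix
\section{Proof of Lemma \ref{surfaces}}\label{appendix}

Let $Z$ be $\beta$-dense with $j$ vertices and $3j-\beta+k$ edges, and put $m=\beta+k$. Let $f$ be the number of triangles in the sequence from the definition. They are independent in the cycle space of $Z$, so $f\le e(Z)-j+1\le2j+k$. Let $t(e)$ be the number of these triangles containing the edge $e$. Then
$$\sum_e\big(t(e)-2\big)=3f-2e(Z)\le e(Z)-3j+3\le k+2,$$
and at most $\beta$ terms are negative. Hence only $O(m)$ edges have $t(e)\ne2$, and the sum of $t(e)$ over them is $O(m)$.

Take disjoint copies of the triangles and glue them along the edges with $t(e)=2$. The result is a compact surface $\Sigma$, possibly disconnected, with $O(m)$ boundary edges. Every component has a boundary edge, because its last triangle has an edge in no earlier triangle. So $\Sigma$ has $O(m)$ components, and its Euler characteristic satisfies $\chi(\Sigma)\le O(m)$. Let $j'$ be the number of vertices of $\Sigma$. All but $O(m)$ vertices of $Z$ lie in one of the triangles, so $j'\ge j-O(m)$. Moreover,
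$$\chi(\Sigma)=j'-f/2-O(m)\ge j'-j-O(m).$$
It follows that $|j'-j|=O(m)$ and $|\chi(\Sigma)|=O(m)$. Thus $Z$ is obtained from the graph of $\Sigma$ by making $O(m)$ identifications of vertices, merging parallel edges, and adding $O(m)$ vertices and edges. Since $f\le j^2$, there are $j^{O(m)}$ ways to do this.

It remains to count the triangulated surfaces $\Sigma$. Gluing only along a spanning forest of the dual graph gives one triangulated polygon for each component. There are $2^{O(f)}$ choices for these polygons, and $\Sigma$ is obtained by gluing some of their sides in pairs. The images of all sides form a graph $T$ in $\Sigma$ which contains the boundary of $\Sigma$. It has $O(m)$ components and Euler characteristic $\chi(\Sigma)-O(m)$, so its cycle space has dimension $O(m)$.

Delete leaves of $T$ as long as possible. Each deletion corresponds to folding two consecutive sides together. So all the deleted pairs are described by a word of matched brackets and blanks around the polygons, for which there are $2^{O(f)}$ choices. What remains of $T$ has minimum degree at least two. It therefore splits into $O(m)$ boundary edges and $O(m)$ open or closed paths whose inner vertices have degree two. Each of these paths glues two intervals of the remaining sides, so there are $j^{O(m)}$ choices for all of them. Altogether, there are at most $2^{O(f)}j^{O(m)}=2^{O(j)}j^{O(m)}$ possibilities for $Z$.\qed

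\begin{thebibliography}{99}

\bibitem{BHK} E. Babson, C. Hoffman and M. Kahle, The fundamental group of random 2-complexes, {\sl J. Amer. Math. Soc.} 24 (2011), 1--28.

\bibitem{BBM} J. Balogh, B. Bollob\'as and R. Morris, Graph bootstrap percolation, {\sl Random Structures Algorithms} 41 (2012), 413--440.

\bibitem{BMTZ} M. Bidgoli, A. Mohammadian, B. Tayfeh-Rezaie and M. Zhukovskii, Threshold for stability of weak saturation, arXiv:2006.06855.

\bibitem{Bol} B. Bollob\'as, Weakly $k$-saturated graphs, in {\sl Beitr\"age zur Graphentheorie}, Teubner, Leipzig, 1968, 25--31.

\bibitem{BS} R. Boppana and J. Spencer, A useful elementary correlation inequality, {\sl J. Combin. Theory Ser. A} 50 (1989), 305--307.

\bibitem{BH} M. R. Bridson and A. Haefliger, {\sl Metric Spaces of Non-Positive Curvature}, Springer, Berlin, 1999.

\bibitem{CPSTZ} A. Cohen Antonir, Y. Peled, A. Shapira, M. Tyomkyn and M. Zhukovskii, When does a tree activate the random graph?, arXiv:2507.05697.

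\bibitem{DP} O. Dubin and Y. Peled, On the structure of minimally $K_r$-weakly saturated graphs, arXiv:2612.01128.

\bibitem{GGLT} S. J. Gortler, C. Gotsman, L. Liu and D. P. Thurston, On affine rigidity, arXiv:1011.5553.

\bibitem{Gro} M. Gromov, Hyperbolic groups, in {\sl Essays in Group Theory}, Springer, New York, 1987, 75--263.

\bibitem{JLR} S. Janson, T. \L uczak and A. Ruci\'nski, {\sl Random Graphs}, Wiley, New York, 2000.

\bibitem{Kal} G. Kalai, Weakly saturated graphs are rigid, in {\sl Convexity and Graph Theory (Jerusalem, 1981)}, North-Holland, Amsterdam, 1984, 189--190.

\bibitem{KS} D. Kor\'andi and B. Sudakov, Saturation in random graphs, {\sl Random Structures Algorithms} 51 (2017), 169--181.

\bibitem{Lov} L. Lov\'asz, Flats in matroids and geometric graphs, in {\sl Combinatorial Surveys}, Academic Press, London, 1977, 45--86.

\end{thebibliography}
\end{document}
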